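\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{nosep}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{claim}[theo]{Claim}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
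\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\et}{\textrm{\upshape\'et}}
\newcommand{\KC}{\mathrm{KC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}
\title{Hilbert irreducibility and the cdh topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cdh cohomology with coefficients in $\ZZ/n$ of a proper scheme over a Hilbertian field is dual to the homology of the Galois coinvariants of its Gersten complex in Milnor $K$-theory. For smooth schemes this extends Jannsen's analogue of Kato's conjecture from finitely generated fields to all Hilbertian fields and all $n$. The proof rests on a version of Hilbert's irreducibility theorem in every cohomological degree, and uses neither weights nor resolution of singularities. As applications, we describe the lowest negative $K$-group by Milnor symbols, and we obtain a Lefschetz theorem and a Gersten complex for cdh cohomology over an arbitrary field.
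\end{abstract}
\tableofcontents

\section*{Introduction}

The starting point of this article is the work of Kelly and Saito \cite{KS24}, who explain Weibel's vanishing of negative $K$-theory by a bound on the homotopy dimension of a topos. For a Noetherian scheme $X$ of dimension $d$, the corner of their descent spectral sequence recovers the isomorphism
\begin{equation}\label{eq:KST}
K_{-d}(X)\simeq H^d_{\cdh}(X,\ZZ)
\end{equation}
of Kerz, Strunk and Tamme \cite[Cor.~D]{KST}. A dimension bound tells us where cdh cohomology stops. It does not tell us what the remaining groups are, and the usual way to compute them is to resolve singularities. For varieties and finite coefficients, we compute them directly from the function fields of subvarieties. The answer is a complex which originates in the study of Hasse principles \cite{Kat}, \cite{Jan}.

Let $k$ be a field with algebraic closure $\ol k$, and put $G=\Aut(\ol k/k)$. All schemes over a field are separated and of finite type. For a $k$-scheme $X$, we write $\ol X=X\otimes_k\ol k$, and $X_{(a)}$ for the set of points of dimension $a$. Fix an integer $n\geq 1$, which may be divisible by the characteristic. Put $\Lambda=\ZZ/n$ and $A^\vee=\Hom(A,\Lambda)$.

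\begin{defi}\label{def:KC}
We let $\KC(X)$ be the complex of $G$-coinvariants of the Gersten complex
\begin{equation}\label{eq:Gersten}
\cdots\to\bigoplus_{x\in \ol X_{(a)}}K^M_a(\ol k(x))/n\to\cdots\to
\bigoplus_{x\in \ol X_{(1)}}\ol k(x)^\times/n\to\bigoplus_{x\in \ol X_{(0)}}\ZZ/n,
\end{equation}
where the points of dimension $a$ sit in homological degree $a$.
\end{defi}

For $k$ finite this is the complex of Kato's conjecture \cite{Kat}. For finitely generated fields it was studied by Jannsen, who proved the following result in characteristic zero. Kerz and Saito obtained the case of positive characteristic using Gabber's alterations.

\begin{theo}[{\cite[\S\S4--5]{Jan}, \cite[\S3]{KeS}}]\label{thm:Jannsen}
Let $X$ be smooth and projective over a finitely generated field $k$, and let $\ell$ be a prime invertible in $k$. Then the analogue of $\KC(X)$ with coefficients in $\QQ_\ell/\ZZ_\ell$ is exact in positive degrees.
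\end{theo}

For singular schemes, such complexes are compared with weight homology, see \cite{Jan} and \cite{KS17}. These methods have three limitations. They use Deligne's weights, which are not available over fields such as $\CC(t)$. They use divisible coefficients, since weights do not control torsion. Finally, at the characteristic they need resolution of singularities (see \cite{PS} for recent work in large characteristic).

Our main theorem removes all three. The only property of $k$ that we use is Hilbert's irreducibility theorem. Recall that the class of Hilbertian fields contains all infinite finitely generated fields, the field $\QQ^{\mathrm{ab}}$, and the fields $k_0(t)$ and $k_0((t_1,t_2))$ for every field $k_0$ \cite[Ch.~13, 15, 16]{FJ}. We write $H^*_{c,\cdh}(X,\Lambda)$ for the cdh cohomology of a compactification of $X$ relative to its boundary.

\begin{theo}[Theorem \ref{thm:main}]\label{intro:main}
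Let $X$ be a scheme over a Hilbertian field. For all $a$ and $n$, there is a canonical isomorphism of finite groups
\[H_a(\KC(X))\simeq H^a_{c,\cdh}(X,\ZZ/n)^\vee .\]
If $X$ is smooth, proper and connected, then $\KC(X)$ is a resolution of $\ZZ/n$.
\end{theo}

The passage to coinvariants is essential. By a theorem of Schoen \cite{Sch}, the complex \eqref{eq:Gersten} itself can have infinite homology for an abelian threefold over $\QQ$. In the top degree, Theorem \ref{intro:main} and \eqref{eq:KST} give the following formula.

\begin{coro}[Corollary \ref{cor:negK}]
If $X$ is proper of dimension $d$ over a Hilbertian field, then $\Hom(K_{-d}(X),\ZZ/n)$ is the kernel of the tame symbol
\[\Bigl(\bigoplus_{x\in \ol X_{(d)}}K^M_d(\ol k(x))/n\Bigr)_G\to
\Bigl(\bigoplus_{x\in \ol X_{(d-1)}}K^M_{d-1}(\ol k(x))/n\Bigr)_G .\]
\end{coro}

Base change from $k$ to $k(t)$ does not alter the groups $H^*_{c,\cdh}(X,\Lambda)$, so these results compute them over every field. We also deduce a Hasse principle for arbitrary function fields over Hilbertian fields, Corollary \ref{cor:Hasse}.

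Next we explain the role of Hilbert's theorem. It implies that a nonzero class in $H^1$ of a smooth variety is nonzero at some closed point. We prove a generalization to all degrees. Note that the dimension $m-1$ below is one less than in the weak Lefschetz theorem.

\begin{theo}[Theorem \ref{thm:etale}]\label{intro:etale}
Let $X$ be proper over a Hilbertian field and let $m\geq1$. There is a closed subscheme $Z\subset X$ of dimension $\leq m-1$ such that
\[H^m_{\cdh}(X,\Lambda)\to H^m_{\et}(X,\Lambda)\to H^m_{\et}(Z,\Lambda)\]
is exact. If $X$ is smooth, the second map is injective.
\end{theo}

Working over $k(t)$, we obtain a result over any field which complements the dimension bound of \cite{KS24}. It says that the filtration by dimension of subvarieties behaves, for cdh cohomology, like the filtration of a CW complex by skeleta. In characteristic zero it can also be deduced from resolution of singularities.

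\begin{theo}[Theorem \ref{thm:cousin}]\label{intro:cousin}
Let $X$ be a scheme over any field $k$.
\begin{itemize}
\item[(1)] For each $m$, there is a closed subscheme $Z\subset X$ of dimension $\leq m$ such that $H^m_{c,\cdh}(X,\Lambda)\to H^m_{c,\cdh}(Z,\Lambda)$ is injective.
\item[(2)] The groups $H^*_{c,\cdh}(X,\Lambda)^\vee$ are the homology of a quotient complex of $\KC(X)$ with terms $\bigoplus_{x\in X_{(a)}}\St(k(x))$, where $\St(F)$ depends only on the extension $F/k$.
\end{itemize}
\end{theo}

Finite fields are not Hilbertian, and for them we claim only Theorem \ref{intro:cousin}.

Finally, we outline the proofs. We identify cdh cohomology with the cohomology of a Berkovich space, and study the cone of its map to \'etale cohomology. The main point is that this cone vanishes generically in degrees $\leq \dim X$ over the field $k(s_1,s_2,\dots)$, Theorem \ref{thm:generic}. We fibre $X$ in curves. On a fibre, the obstruction consists of torsors that are not locally trivial. By stable reduction, these are detected at points where one of finitely many rational functions $h$ has transcendental residue, uniformly in the fibre. Removing the hypersurfaces $h=s$, for a new variable $s$, kills the obstruction. Hilbert's theorem then lets us specialize the variables.

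Several ingredients have precedents. Induction along fibrations in curves with constructible coefficients is the method of Nori \cite{Nor}. Testing covers of a curve along the special fibre of a model goes back to S.~Saito \cite{Sai}. The homotopies in \S\ref{sec:prelim} are Berkovich's \cite{Ber90}, \cite{Ber99}, and he compared topological and \'etale cohomology rationally, using weights, in \cite{Ber00}.

\section{Preliminaries from non-archimedean geometry}\label{sec:prelim}

By a sheaf on a scheme we mean a constructible \'etale sheaf of $\Lambda$-modules. It is called lisse if it is locally constant.

\subsection{Berkovich spaces}

A valued field is a field $K$ with a non-archimedean absolute value, possibly trivial. For a $K$-scheme $X$, let $|X|$ be the topological space underlying the analytification of $X$ over the completion of $K$. If $X=\Spec A$, this is the space of multiplicative seminorms on $A$ extending the absolute value of $K$. For $x\in|X|$, let $\cH(x)$ be the completed residue field, $\tH(x)$ the residue field of $\cH(x)$, and $G_x$ the absolute Galois group of $\cH(x)$. For a sheaf $M$ on $X$, let $R\eps_*M$ be the derived direct image of its analytification under the projection from the \'etale site to $|X|$. We use the following facts.
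\begin{itemize}
\item[(B1)] The space $|X|$ is locally compact and Hausdorff, and $H^i_c(|X|,-)=0$ for $i>\dim X$. For $f:X\to Y$, the fibre of $|f|$ over $y$ is $|X_y|$, where $X_y=X\times_Y\Spec\cH(y)$. If $f$ is proper, so is $|f|$. For a valued extension $L/K$, the map $|X_L|\to|X|$ is proper. It is the quotient by the Galois group if $K$ is complete and $L$ is its completed algebraic closure. See \cite[\S1.3, Ch.~3]{Ber90} and \cite[\S\S1.2, 1.4]{Ber93}.
\item[(B2)] We have $(R^j\eps_*M)_x=H^j(G_x,M_{\ol x})$ \cite[Prop.~4.2.4]{Ber93}. Hence $R^j\eps_*$ commutes with restriction to subschemes and to fibres, and with extension by zero.
\item[(B3)] For $f:X\to Y$, we have $R|f|_!R\eps_*M\simeq R\eps_*Rf_!M$. For proper $f$ this follows from the comparison theorem \cite[Cor.~7.1.4]{Ber93}, which holds for all torsion sheaves. The general case follows by compactification and (B2).
\end{itemize}
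If $X'\to X$ is a torsor under a finite group $\Gamma$, then $|X|=|X'|/\Gamma$. The stabilizer of a point above $x$ is the corresponding image of $G_x$ in $\Gamma$.

\subsection{Gauss extensions}

Let $s=(s_i)$ be a finite or countable family of variables, and give $L=K(s)$ the Gauss norm. If $K$ is trivially valued, so is $L$. The projection $\pi:|X_L|\to|X|$ has a continuous section $\sigma$. For $X=\Spec A$, it is given on $A[s]$ by
\[\Bigl|\Bigl(\sum_J a_Js^J\Bigr)(\sigma x)\Bigr|=\max_J|a_J(x)| .\]
The field $\cH(\sigma x)$ is the completion of $\cH(x)(s)$ for the Gauss norm.

\begin{lemm}\label{lem:Gauss}
For every sheaf $M$ on $X$, the map $\eps_*M\to R\pi_*\eps_*M_L$ is an isomorphism.
\end{lemm}
\begin{proof}
Suppose first that $X=\Spec A$. For $z\in|X_L|$, $r\in[0,1]$ and $a\in A[s]$, put
\[|a(h_rz)|=\max_J|(\partial^{[J]}a)(z)|\,r^{|J|},\]
where $\partial^{[J]}$ are the Hasse derivatives with respect to $s$. This seminorm is multiplicative, being induced from $\cH(z)[T]$ by $s\mapsto s(z)+T$. It restricts to the Gauss norm on $K[s]$, so it is a point of $|X_L|$. The map $(r,z)\mapsto h_rz$ is continuous and functorial in $X$. We have $\pi h_r=\pi$ and $h_0=\mathrm{id}$, and $h_1=\sigma\pi$ because $|s_i(z)|=1$.

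The assertion of the lemma concerns stalks, so by (B2) we may check it on the strata of $X$. Thus we may assume that $X$ is affine and that $M$ is associated with a $\Gamma$-module $N$ and a $\Gamma$-torsor $X'\to X$. For a compact Hausdorff $\Gamma$-space $Y$ with quotient map $q$, put
\[\Psi(Y)=R\Gamma(Y/\Gamma,(q_*N)^\Gamma).\]
Proper base change gives $\Psi(Y)\simeq\Psi(Y\times[0,1])$, so $\Psi$ inverts equivariant homotopy equivalences. For $x\in|X|$, let $O\subset|X'|$ be the orbit above $x$ and $Y\subset|X'_L|$ its inverse image. The stalk at $x$ of the map in question is $\Psi(O)\to\Psi(Y)$. The homotopy $h$ on $|X'_L|$ shows that $Y\to O$ is an equivariant homotopy equivalence.
\end{proof}

From now on, a field denoted by $k$ and its purely transcendental extensions carry the trivial absolute value.

\subsection{Comparison with the cdh topology}

The following is well known, and (2) is a special case of the results of \cite{Ber99}. We include a proof.

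\begin{prop}\label{prop:cdh}
Let $X$ be a $k$-scheme.
\begin{itemize}
\item[(1)] There is a natural isomorphism $H^*_{c,\cdh}(X,\Lambda)\simeq H^*_c(|X|,\Lambda)$.
\item[(2)] If $X$ is smooth, proper and connected, then $R\Gamma(|X|,\Lambda)=\Lambda$.
\end{itemize}
\end{prop}
\begin{proof}
Let $|X|^\circ\subset|X|$ be the compact subspace of points that have a centre on $X$. It is all of $|X|$ if $X$ is proper. If $X=\Spec A$, it consists of the seminorms bounded by $1$ on $A$.

(1) Take an abstract blowup square or a Nisnevich square over $X$, given by $X'\to X$ and a closed, respectively open, subscheme $Y\subset X$ with inverse image $Y'$. In both cases $|Y|^\circ$ is closed in $|X|^\circ$ with inverse image $|Y'|^\circ$. The proper map $|X'|^\circ\setminus|Y'|^\circ\to|X|^\circ\setminus|Y|^\circ$ is bijective, by the valuative criterion in the first case and by Hensel's lemma in the second. Hence $X\mapsto R\Gamma(|X|^\circ,\Lambda)$ is a cdh sheaf \cite{Voe}, and it receives a map from $R\Gamma_{\cdh}(-,\Lambda)$.

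To see that this map is an isomorphism, it suffices by \cite{GK} to consider stalks at henselian valuation rings $R\supset k$. The cohomology of compact Hausdorff spaces turns cofiltered limits into colimits. So we must show that the space of multiplicative seminorms on $R$ bounded by $1$ is acyclic, and it suffices to do so for valuation rings of finite rank. That space is then a point or a closed interval, with one segment for each pair of consecutive primes. Now apply the resulting isomorphism to a compactification of $X$ and to its boundary.

(2) Let $U=\Spec A$ be a nonempty open subscheme of $X$ which is \'etale over an affine space, and let $\partial^{[J]}$ be the resulting Hasse derivatives. Put $|a(h_rx)|=\sup_J|(\partial^{[J]}a)(x)|r^{|J|}$ for $x\in|U|^\circ$. For $r<1$ this is a multiplicative seminorm, continuous in $(r,x)$. If $a\neq0$, finitely many of its derivatives generate the unit ideal, so $r^N\leq|a(h_rx)|\leq1$ for some $N$ independent of $x$. Thus $h$ contracts $|U|^\circ$ to the trivial norm. Cover $X$ by finitely many such $U$. All their intersections are of the same kind, and Zariski descent gives the result.
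\end{proof}

\subsection{The affine Lefschetz theorem}

\begin{defi}
Let $M$ be a sheaf on a $k$-scheme $U$. We call $U$ \emph{good of dimension $d$} (for $M$) if $U$ is affine, $\ol U_{\mathrm{red}}$ is smooth of pure dimension $d$, and $M$ is lisse.
\end{defi}

\begin{lemm}\label{lem:Artin}
Let $U$ be good of dimension $d$.
\begin{itemize}
\item[(1)] $H^i_c(\ol U,M)=0$ for $i<d$.
\item[(2)] If $Z\subset U$ is the zero locus of $c\geq 1$ functions, then $H^i_c(\ol Z,M)=0$ for $i<d-c$.
\end{itemize}
\end{lemm}
\begin{proof}
(1) We may assume that $k=\ol k$, that $U$ is smooth and connected, and that $M$ is killed by a prime $p$. If $p$ is invertible, this is Artin's theorem combined with Poincar\'e duality.

Let $p$ be the characteristic. Pass to the cover of degree prime to $p$ given by a Sylow $p$-subgroup of the monodromy group. Then $M$ is an iterated extension of constant sheaves, so we may assume $M=\FF_p$. Write $U=X\setminus D$, with $X$ projective and $D$ an effective Cartier divisor. The Artin--Schreier sequence identifies $H^i_c(U,\FF_p)$ with the Frobenius fixed part of the finite dimensional space $H^i(X,\cO(-aD))$, for every $a\geq1$. So $H^i_c(U,\FF_p)$ embeds in $\varprojlim_aH^i(X,\cO(-aD))$. By coherent duality this limit is dual to $H^{d-i}(U,\omega_U)$, which is zero for $i<d$.

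(2) The scheme $U\setminus Z$ is covered by $c$ principal open subschemes, all of whose intersections are good. The Mayer--Vietoris spectral sequence and (1) give $H^i_c(\ol U\setminus\ol Z,M)=0$ for $i\leq d-c$. The localization sequence concludes the proof.
\end{proof}

\section{Definition of the comparison complex}

In this section, $X$ is a $k$-scheme and $M$ is a sheaf on $X$.

\begin{defi}
We put
\begin{gather*}
T(X,M)=R\Gamma_c(|X|,\eps_*M),\qquad E(X,M)=R\Gamma_c(|X|,R\eps_*M),\\
C(X,M)=R\Gamma_c(|X|,\tau^{\geq1}R\eps_*M),
\end{gather*}
and call $C(X,M)$ the \emph{comparison complex}. We denote their cohomology groups by $T^m$, $E^m$ and $C^m$, and we omit $M$ when it is clear.
\end{defi}

By (B3), we have $E(X,M)=R\Gamma(G,R\Gamma_c(\ol X,M))$. By Proposition \ref{prop:cdh}, we have $T^m(X,\Lambda)=H^m_{c,\cdh}(X,\Lambda)$. There is an exact sequence
\begin{equation}\label{eq:les}
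\cdots\to C^{m-1}(X)\to T^m(X)\to E^m(X)\to C^m(X)\to T^{m+1}(X)\to\cdots .
\end{equation}
For a closed subscheme $Z\subset X$ and $\Phi\in\{T,E,C\}$, (B2) gives a triangle
\begin{equation}\label{eq:loc}
\Phi(X\setminus Z)\to\Phi(X)\to\Phi(Z).
\end{equation}
If $U$ is good of dimension $d$, Lemma \ref{lem:Artin} gives
\begin{equation}\label{eq:good}
E^m(U)=0\ \text{ for } m<d,\qquad E^d(U)=H^d_c(\ol U,M)^G,
\end{equation}
and the last group is finite.

\begin{defi}
An open subscheme $U\subset X$ is \emph{large} if $\dim(X\setminus U)<\dim X$. A covariant functor $\Phi$ from large open subschemes to abelian groups \emph{vanishes generically} if every large $U$ contains a large $U'$ such that $\Phi(U')\to\Phi(U)$ is zero.
\end{defi}

\begin{rema}\label{rem:ext}
The good large open subschemes are cofinal among the large ones. If $\Phi'\to\Phi\to\Phi''$ is exact and $\Phi'$, $\Phi''$ vanish generically, then so does $\Phi$.
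\end{rema}

\begin{lemm}\label{lem:detect}
Fix $k$, integers $m$ and $e\geq-1$, and $\Phi\in\{T,E,C\}$. The following are equivalent.
\begin{itemize}
\item[(i)] $\Phi^m$ vanishes generically for every $(X,M)$ with $\dim X>e$.
\item[(ii)] For every $(X,M)$, there is a closed $Z\subset X$ with $\dim Z\leq e$ such that $\Phi^m(X)\to\Phi^m(Z)$ is injective.
\end{itemize}
\end{lemm}
\begin{proof}
By \eqref{eq:loc}, the map $\Phi^m(X)\to\Phi^m(Z)$ is injective exactly when $\Phi^m(X\setminus Z)\to\Phi^m(X)$ is zero. So (ii) implies (i), and (i) implies (ii) by induction on $\dim X$.
\end{proof}

\begin{lemm}\label{lem:basechange}
Let $L=k(s)$ for a finite or countable family of variables $s$. Then $T^m(X)\to T^m(X_L)$ is bijective and $C^m(X)\to C^m(X_L)$ is injective for all $m$.
\end{lemm}
\begin{proof}
The first assertion follows from Lemma \ref{lem:Gauss}. By \eqref{eq:les}, it remains to show that $E^m(X)\to E^m(X_L)$ is injective. For a compactification $j:X\to Y$, we have $E^m(X)=H^m_{\et}(Y,j_!M)$. A class which dies over $L$ dies on $Y\times S$ for some nonempty open $S\subset\bA^r_k$. If $k$ is infinite, restrict it to a rational point of $S$. If $k$ is finite, restrict it to two closed points of coprime degrees and apply the trace.
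\end{proof}

\section{Generic vanishing}

Put $k_r=k(s_1,\dots,s_r)$ and $k_\infty=\bigcup_rk_r$. This section is devoted to the following theorem.

\begin{theo}\label{thm:generic}
Let $M$ be a sheaf on a $k_\infty$-scheme $X$ of dimension $d$. Then $C^m(-,M)$ vanishes generically on $X$ for all $m\leq d$.
\end{theo}

We argue by induction on $d$. A fibration in curves splits the comparison complex into three pieces. Two of them come from the base, and we kill the third by using a new variable.

\subsection{Fibrations in curves}\label{sec:fib}

In this subsection and the next, $k$ is any field and $d\geq1$. Let $B=\bA^{d-1}_k$, let $U\subset B\times\bA^1$ be a nonempty open subscheme with projection $f:U\to B$, and let $M$ be a lisse sheaf on $U$. Put
\[M^i_U=R^if_!M,\qquad \cQ(U)=|f|_!R^1\eps_*M .\]
The fibres of $f$ are open in the affine line, so $M^i_U=0$ unless $i=1,2$. An element $q$ of the stalk $\cQ(U)_y$ is a compactly supported section of $R^1\eps_*M$ on $|U_y|$. It is determined by its germs $q_x\in H^1(G_x,M_{\ol x})$.

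\begin{lemm}\label{lem:filtration}
\begin{itemize}
\item[(1)] The complex $R|f|_!\eps_*M$ is concentrated in degree $1$, and there is an exact sequence
\[0\to R^1|f|_!\eps_*M\to\eps_*M^1_U\to\cQ(U)\to0 .\]
\item[(2)] The complex $C(U,M)$ has a filtration, functorial for inclusions of open subschemes, with graded pieces
\[R\Gamma_c(|B|,\cQ(U))[-1],\qquad C(B,M^1_U)[-1],\qquad E(B,M^2_U)[-2].\]
\end{itemize}
\end{lemm}
\begin{proof}
Put $\mathcal R=R|f|_!\tau^{\geq1}R\eps_*M$. By (B3), there is a triangle
\[R|f|_!\eps_*M\to R\eps_*Rf_!M\to\mathcal R .\]
The first term lies in degrees $\leq1$ by (B1). The other two lie in degrees $\geq1$, and their first cohomology sheaves are $\eps_*M^1_U$ and $\cQ(U)$. This proves (1), and shows that $\tau^{\geq2}\mathcal R\simeq\tau^{\geq2}R\eps_*Rf_!M$. Therefore we have triangles
\[\cQ(U)[-1]\to\mathcal R\to\tau^{\geq2}\mathcal R,\qquad
(\tau^{\geq1}R\eps_*M^1_U)[-1]\to\tau^{\geq2}\mathcal R\to R\eps_*M^2_U[-2].\]
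Applying $R\Gamma_c(|B|,-)$ gives (2).
\end{proof}

\subsection{Test functions}

\begin{prop}\label{prop:test}
After replacing $U$ by a smaller nonempty open subscheme, there is a finite set $\cP$ of nonzero polynomials on $\bA^d_k$ with the following property. For every $y\in|B|$ and every nonzero $q\in\cQ(U)_y$, there are $x\in|U_y|$ and $t,t'\in\cP$ such that
\begin{itemize}
\item[(i)] $q_x\neq0$;
\item[(ii)] $|t(x)|=|t'(x)|\neq0$, and the residue of $t(x)/t'(x)$ is transcendental over $\tH(y)$.
\end{itemize}
\end{prop}
\begin{proof}
First remove the sections $0$ and $1$ of $B\times\bA^1$ from $U$. After this, we only replace $U$ by $f^{-1}(B^\circ)$ for a nonempty open $B^\circ\subset B$, which we shrink several times. The stalks of $\cQ(U)$ outside $|B^\circ|$ are then zero.

\begin{claim}\label{claim:cover}
After shrinking $B^\circ$, there is a torsor $V\to U$ under a finite group $\Gamma$ with the following property. Let $y\in|B^\circ|$ and $q\in\cQ(U)_y$. Let $v,v'\in|V_y|$ lie on the same connected component of $V_y$, with images $x,x'\in|U_y|$. If the stabilizers satisfy $\Gamma_v\subset\Gamma_{v'}$ and $q_x\neq0$, then $q_{x'}\neq0$.
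\end{claim}

We may assume that $M^1_U$ is lisse on $B^\circ$, and constant on a connected finite \'etale cover $B_1\to B^\circ$. Let $j:U\to\bP^1_B$ be the inclusion. Since $f_!M=0$, proper base change gives
\begin{equation}\label{eq:torsors}
H^1_{\et}(\bP^1_S,j_!M)\simeq H^0(S,M^1_U)
\end{equation}
for every morphism $S\to B^\circ$. Thus each of the finitely many elements of $H^0(B_1,M^1_U)$ defines an $M$-torsor on $U\times_BB_1$. View these torsors as finite \'etale $U$-schemes, and let $V\to U$ be a Galois cover which splits all of them.

By Lemma \ref{lem:filtration}(1) and \eqref{eq:torsors} for $S=\Spec\cH(y)$, the element $q$ comes from a class in $H^1_{\et}(\bP^1_{\cH(y)},j_!M)$. Let $P\to U_y$ be the associated $M$-torsor. Then $q_x$ is the class of the fibre of $P$ at $x$. After base change to a point of $B_1\times_B\Spec\cH(y)$, the torsor $P$ becomes a fibre of one of the torsors above. Hence $V_y$ splits $P$.

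Let $W$ be the component of $V_y$ carrying $v$ and $v'$, and let $\Gamma_W$ be its stabilizer. Then $P$ corresponds to a finite $\Gamma_W$-set, and $q_x=0$ exactly when $\Gamma_v$ has a fixed point in this set. The same holds for $x'$ and $v'$, which proves the claim.

\medskip
Next we define $\cP$. Each component of the geometric generic fibre of $V\to B$ is a smooth projective curve with at least three points removed. By \cite[2.24]{dJ}, there are a projective $\ZZ$-scheme $\cM$ and a stable pointed curve $\cC\to\cM$ having all these pointed curves among its geometric fibres. Here $\cM$ is a disjoint union of finite covers of moduli stacks of stable pointed curves. So after shrinking $B^\circ$, there is a finite surjection $\tilde B\to B^\circ$ with $\tilde B$ integral, such that
\[V\times_B\tilde B=\coprod_iW_i .\]
Each $W_i$ is the complement of the marked sections in the pullback of $\cC$ along a morphism $\tilde B\to\cM$, and this pullback is smooth over $\tilde B$. In particular, $W_i$ is integral and finite over $U$.

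Let $\cC'\to\cC$ be the blowup of the first Fitting ideal of $\Omega_{\cC/\cM}$. It is an isomorphism over the smooth locus of $\cC\to\cM$, so each $W_i$ maps to $\cC'$. \'Etale locally at a node, $\cC$ is given by an equation $u_1u_2=a$ and the ideal is $(u_1,u_2)$. Choose a finite affine open cover of $\cC'$, and finitely many ring generators for each chart.

Let $h$ be one of these generators, for a chart which meets the image of $W_i$. Then $h$ is a rational function on $W_i$, so it satisfies a relation
\begin{equation}\label{eq:relation}
\sum_jt_jh^j=0,
\end{equation}
where the $t_j$ are polynomials on $\bA^d_k$, not all zero. Fix one relation for each pair $(i,h)$, and let $\cP$ be the set of all their nonzero coefficients. Shrink $B^\circ$ so that no element of $\cP$ vanishes identically on a fibre of $B^\circ\times\bA^1\to B^\circ$.

\medskip
Now let $q\in\cQ(U)_y$ be nonzero. Choose $v\in|V_y|$ above a point where the germ of $q$ is nonzero. Let $\Omega$ be the completed algebraic closure of $\cH(y)$, with valuation ring $\cO_\Omega$ and residue field $\tilde\Omega$. Lift $y$ to an $\Omega$-point of $\tilde B$, and lift $v$ to a point $w$ of $|V_\Omega|=\coprod_i|W_{i,\Omega}|$, say $w\in|W_{i,\Omega}|$. The group $\Gamma\times G_y$ acts on $|V_\Omega|$.

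\begin{claim}\label{claim:vertex}
There is $w'\in|W_{i,\Omega}|$, fixed by the stabilizer of $w$ in $\Gamma\times G_y$, at which one of the generators $h$ is defined, has absolute value $1$, and has residue transcendental over $\tilde\Omega$.
\end{claim}

The $\Omega$-point of $\cM$ attached to $W_i$ extends to $\cO_\Omega$. The pullback $\cW$ of $\cC$ is the stable model of $W_{i,\Omega}$. By uniqueness of stable models, the stabilizer of $w$ acts semilinearly on $\cW$. It fixes the reduction $z$ of $w$ in the special fibre.

If $z$ is not a node, it lies on a single component of the special fibre. In this case let $w'$ be the unique point which reduces to the generic point of that component.

If $z$ is a node, the points reducing to $z$ form an open annulus $|a|<|u_1|<1$ \cite[Prop.~2.3]{BL}. In this case let $w'$ be the Gauss point of radius $|a|^{1/2}$. It is the unique point of the annulus at which $u_1/u_2=u_1^2/a$ is a unit with residue transcendental over $\tilde\Omega$. This condition does not depend on the generators $u_1,u_2$ of the Fitting ideal, since changing them changes the residue by an element of $\mathrm{PGL}_2(\tilde\Omega)$.

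In both cases $w'$ is determined by $z$, so it is fixed by the stabilizer of $w$. By properness, $\Spec\cH(w')\to\cC'$ extends to the valuation ring of $\cH(w')$, and the extension lands in one of the charts. The generators of this chart have absolute value $\leq1$ at $w'$.

Suppose that all their residues lie in $\tilde\Omega$. Then $\Spec\tH(w')\to\cC'$ factors through $\Spec\tilde\Omega$. In the first case, this says that $w'$ reduces to a closed point of $\cW$, which is false. In the second case, as $\tilde\Omega$ is algebraically closed, the lift of this map to an \'etale neighbourhood on which $u_1/u_2$ is regular also factors through $\Spec\tilde\Omega$. Then the residue of $u_1/u_2$ lies in $\tilde\Omega$, which is false again. This proves the claim.

\medskip
Let $v'\in|V_y|$ and $x\in|U_y|$ be the images of $w'$. Since $|V_y|=|V_\Omega|/G_y$, the group $\Gamma_v$ is the projection to $\Gamma$ of the stabilizer of $w$. So $\Gamma_v\subset\Gamma_{v'}$, and (i) follows from Claim \ref{claim:cover}.

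The point $x$ lies over the generic point of $U_y$, so no element of $\cP$ vanishes at $x$. In the relation \eqref{eq:relation} for $(i,h)$, choose $l$ with $|t_l(x)|$ maximal. Divide by $t_l(x)$ and reduce. We find that the residue of $h(w')$ is a root of a nonzero polynomial whose coefficients are the residues of the $t_j(x)/t_l(x)$. By Claim \ref{claim:vertex}, one of these coefficients is transcendental over $\tH(y)$. This gives (ii).
\end{proof}

\begin{prop}\label{prop:kill}
Let $U$ be as in Proposition \ref{prop:test}. Let $s$ be one variable, and put $U'=U_{k(s)}$ and $B'=B_{k(s)}$. There is a closed $Z\subset U'$ with $\dim Z<d$ such that
\[H^*_c(|B'|,\cQ(U'\setminus Z))\to H^*_c(|B'|,\cQ(U'))\]
is zero.
\end{prop}
\begin{proof}
Let $\pi:|B'|\to|B|$ be the projection and $\sigma$ its Gauss section. Consider the exact sequence of Lemma \ref{lem:filtration}(1). Lemma \ref{lem:Gauss}, applied to $(U,M)$ and $(B,M^1_U)$, shows that
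\begin{equation}\label{eq:Q1}
\cQ(U)\simeq R\pi_*\cQ(U').
\end{equation}
The same lemma over $\cH(y)$, applied to $U_y$ and $\Spec\cH(y)$, shows that $\cQ(U)_y\to\cQ(U')_{\sigma y}$ is bijective for all $y$. That is,
\begin{equation}\label{eq:Q2}
\cQ(U)\simeq\sigma^*\cQ(U').
\end{equation}
In the sequence
\[H^*_c(|B|,\cQ(U))\xrightarrow{\pi^*}H^*_c(|B'|,\cQ(U'))\xrightarrow{\sigma^*}H^*_c(|B|,\sigma^*\cQ(U')),\]
the first map is bijective by \eqref{eq:Q1} and the composite is bijective by \eqref{eq:Q2}. So $\sigma^*$ is bijective. It therefore suffices to find $Z$ such that $\cQ(U'\setminus Z)\to\cQ(U')$ is zero on the stalk at $\sigma y$ for every $y\in|B|$.

Let $Z$ be the union of the hypersurfaces $t=st'$ for $t,t'\in\cP$. An element of the image at $\sigma y$ has zero germs along $|Z|$. By \eqref{eq:Q2}, it is the pullback of some $q\in\cQ(U)_y$. Suppose $q\neq0$, and take $x,t,t'$ as in Proposition \ref{prop:test}. By (ii), the substitution $s\mapsto t(x)/t'(x)$ embeds $\cH(y)(s)$, with the Gauss norm, isometrically in $\cH(x)$. So it defines a point $x^\sharp\in|Z|$ which lies over both $x$ and $\sigma y$, and which satisfies
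\[\cH(x^\sharp)=\cH(x).\]
The germ at $x^\sharp$ of the pullback of $q$ is therefore $q_x$. It is nonzero by (i), a contradiction.
\end{proof}

\subsection{End of the proof}

We now prove Theorem \ref{thm:generic}. For $d=0$ there is nothing to show, since $C^m=0$ for $m\leq0$.

Let $d\geq1$. We may assume that $X$ is affine, and choose a finite morphism $g:X\to\bA^d$. The subschemes $g^{-1}(U)$, for $U\subset\bA^d$ nonempty and open, are cofinal among the large open subschemes of $X$. As $|g|_*$ is exact, (B3) gives $C(g^{-1}(U),M)\simeq C(U,g_*M)$. So we may assume that $X$ is open in $\bA^d$, and then that $M$ is lisse.

We apply \S\ref{sec:fib} over the field $k_\infty$. By Lemma \ref{lem:filtration}(2) and Remark \ref{rem:ext}, it suffices to show that for $m\leq d$ the three functors
\[U\mapsto H^{m-1}_c(|B|,\cQ(U)),\qquad U\mapsto C^{m-1}(B,M^1_U),\qquad U\mapsto E^{m-2}(B,M^2_U)\]
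vanish generically.

Replacing $U$ by $f^{-1}(B^\circ)$, for a nonempty open $B^\circ\subset B$, replaces the last two groups by $C^{m-1}(B^\circ,M^1_U)$ and $E^{m-2}(B^\circ,M^2_U)$. As $m-1\leq\dim B$, the second functor vanishes generically by induction. As $m-2<\dim B$, the third does so by \eqref{eq:good}.

For the first functor, note that a given pair $(U,M)$ is defined over some $k_r$. So it is defined over $k'=k(s_i\mid i\neq r+1)$, and $k_\infty=k'(s_{r+1})$. Propositions \ref{prop:test} and \ref{prop:kill}, applied over $k'$, provide a nonempty open subscheme of $U$ for which the transition map is zero. This proves Theorem \ref{thm:generic}. \qed

\medskip
As a by-product we get a finiteness statement. For constant coefficients, it also follows from the theorem of Hrushovski and Loeser \cite[Ch.~14]{HL}.

\begin{coro}\label{cor:finite}
For every field $k$ and every sheaf $M$ on a $k$-scheme $X$, the groups $T^m(X,M)$ are finite.
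\end{coro}
\begin{proof}
By Lemma \ref{lem:basechange}, it suffices to treat schemes over $k_\infty$. We use induction on $d=\dim X$, and by (B1) we may assume $m\leq d$. By Theorem \ref{thm:generic}, there is a good large $U\subset X$ such that $C^{m-1}(U)\to C^{m-1}(X)$ is zero. By \eqref{eq:les}, the map $T^m(U)\to T^m(X)$ factors through a subgroup of $E^m(U)$, which is finite by \eqref{eq:good}. The group $T^m(X\setminus U)$ is finite by induction, and we conclude by \eqref{eq:loc}.
\end{proof}

\section{Hilbertian fields}

In this section we eliminate the variables $s_i$. We use the following form of the Hilbertian property, see \cite[\S\S12.1, 13.1]{FJ}.

\begin{defi}
A field $k$ is \emph{Hilbertian} if for every $r\geq1$, every nonempty open $S\subset\bA^r_k$ and every connected finite \'etale cover $S'\to S$, there is a point of $S(k)$ with connected fibre.
\end{defi}

\begin{theo}\label{thm:Hilbert}
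Let $M$ be a sheaf on a scheme $X$ over a Hilbertian field $k$, and let $m\geq0$. There is a closed $Z\subset X$ with $\dim Z\leq m-1$ such that $C^m(X,M)\to C^m(Z,M)$ is injective.
\end{theo}

Hilbert's theorem controls Galois cohomology only in degrees $0$ and $1$. The next lemma records this, and Lemma \ref{lem:Artin}(2) will ensure that no other degree occurs.

\begin{lemm}\label{lem:HIT}
Let $k$ be Hilbertian and $S\subset\bA^r_k$ nonempty and open. Let $N$ be a bounded complex on $S$ whose cohomology sheaves $N^i$ are lisse, and zero for $i<m-1$. A class $e\in H^m_{\et}(S,N)$ which vanishes at every point of $S(k)$ is zero.
\end{lemm}
\begin{proof}
There is an exact sequence
\[0\to H^1_{\et}(S,N^{m-1})\to H^m_{\et}(S,N)\to H^0(S,N^m),\]
and a compatible one at each rational point. A section of a lisse sheaf on $S$ which vanishes at one point is zero. So $e$ is the class of an $N^{m-1}$-torsor which has a rational point above each $y\in S(k)$. Let $S'\to S$ be a connected Galois cover splitting this torsor, and take $y$ with connected fibre in $S'$. Then the Galois group of $y$ surjects onto that of $S'/S$. Hence the torsor has a section.
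\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hilbert}]
We may assume $m\geq1$. By Lemma \ref{lem:detect}, we have to show that $C^m$ vanishes generically in dimension $d\geq m$. Let $U$ be good of dimension $d$. The group $C^m(U)$ is finite by \eqref{eq:les}, \eqref{eq:good} and Corollary \ref{cor:finite}. So it is enough to prove the following, and then to remove from $U$ one subscheme for each nonzero class.

\begin{claim}
If $\alpha\in C^m(U)$ vanishes on every closed subscheme of $U$ of dimension $<m$, then $\alpha=0$.
\end{claim}

By Theorem \ref{thm:generic} and Lemma \ref{lem:detect}, the group $C^m(U_{k_\infty})$ injects into $C^m$ of a closed subscheme of dimension $<m$. This subscheme is defined over some $k_r$ with $r\geq 1$. By Lemma \ref{lem:basechange}, we obtain a closed $Z\subset U_{k_r}$ with $\dim Z<m$ such that
\begin{equation}\label{eq:inj}
C^m(U)\to C^m(Z)\quad\text{is injective.}
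\end{equation}
By prime avoidance, we may enlarge $Z$ to the zero locus of $d-m+1$ functions while keeping $\dim Z<m$.

Spread $Z$ out to a closed subscheme $\cZ\subset U\times S$, with $S\subset\bA^r_k$ nonempty, open and affine. Let $g:\cZ\to S$ be the projection and put $N=Rg_!M$. After shrinking $S$, the fibres of $g$ have dimension $<m$ and the cohomology sheaves of $N$ are lisse. By Lemma \ref{lem:Artin}(2) for the generic fibre, these sheaves vanish in degrees $<m-1$.

By (B1), we have $R^i|g|_!\eps_*M=0$ for $i\geq m$. Together with (B3), this gives an isomorphism of sheaves on $|S|$:
\[R^m\eps_*N\simeq R^m|g|_!\,\tau^{\geq1}R\eps_*M .\]
The map $|\cZ|\to|U|\times|S|$ is proper, so the pullback of $\alpha$ to $|\cZ|$ has proper support over $|S|$. It thus defines a global section $\beta$ of $R^m\eps_*N$, whose germ at $y$ is the image of $\alpha$ on the fibre $\cZ_y$. For $y\in S(k)$, this fibre is a closed subscheme of $U$ of dimension $<m$. Hence $\beta_y=0$.

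Let $\eta\in|S|$ be the trivial norm, so that $\cH(\eta)=k_r$. By (B2), the germ $\beta_\eta$ lies in $H^m_{\et}(k_r,N)$. After shrinking $S$, it extends to a class $e\in H^m_{\et}(S,N)$. The sections of $R^m\eps_*N$ defined by $e$ and $\beta$ have the same germ at $\eta$, so they agree on a neighbourhood of $\eta$. Such a neighbourhood contains all points $y$ with $|h_1(y)|=\dots=|h_c(y)|=1$, for suitable nonzero $h_i\in\cO(S)$. In particular it contains all rational points of a nonempty Zariski open subset.

So after shrinking $S$ once more, $e$ vanishes at every rational point. Lemma \ref{lem:HIT} gives $e=0$, hence $\beta_\eta=0$. Now \eqref{eq:inj} gives $\alpha=0$.
\end{proof}

\begin{coro}\label{cor:anyfield}
Let $M$ be a sheaf on a scheme $X$ over any field $k$, and let $m\geq0$. There is a closed $Z\subset X$ with $\dim Z\leq m$ such that $C^m(X,M)\to C^m(Z,M)$ is injective.
\end{coro}
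\begin{proof}
The field $k(t)$ is Hilbertian \cite[Th.~13.4.2]{FJ}. By Lemma \ref{lem:basechange} and Theorem \ref{thm:Hilbert}, the group $C^m(X)$ injects into $C^m(Z')$ for a closed $Z'\subset X_{k(t)}$ of dimension $\leq m-1$. The schematic image $Z$ of $Z'$ in $X$ has dimension $\leq m$, and the injection factors through $C^m(Z)$.
\end{proof}

\section{Applications to cdh cohomology and $K$-theory}

In this section $M=\Lambda$, so that $T^m(X)=H^m_{c,\cdh}(X,\Lambda)$.

\subsection{\'Etale cohomology}

\begin{theo}\label{thm:etale}
Let $X$ be proper over a Hilbertian field and let $m\geq1$. There is a closed $Z\subset X$ with $\dim Z\leq m-1$ such that
\[H^m_{\cdh}(X,\Lambda)\to H^m_{\et}(X,\Lambda)\to H^m_{\et}(Z,\Lambda)\]
is exact. If $X$ is smooth, the second map is injective.
\end{theo}
\begin{proof}
Take $Z$ as in Theorem \ref{thm:Hilbert}. As $T^i(Z)=0$ for $i\geq m$, we have $E^m(Z)\simeq C^m(Z)$. So the maps from $E^m(X)$ to $E^m(Z)$ and to $C^m(X)$ have the same kernel. By \eqref{eq:les}, this kernel is the image of $T^m(X)$. If $X$ is smooth, then $T^m(X)=0$ by Proposition \ref{prop:cdh}(2).
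\end{proof}

\subsection{A Gersten complex for cdh cohomology}

For a finitely generated extension $F/k$ of transcendence degree $a$, put
\[\St(F)=\varinjlim_UH^a_{c,\cdh}(U,\Lambda)^\vee ,\]
where $U$ runs through the nonempty open subschemes of an integral model of $F$. By \eqref{eq:loc}, there is a niveau spectral sequence \cite[\S3]{BO}
\begin{equation}\label{eq:niveau}
\mathrm{E}^1_{a,b}=\bigoplus_{x\in X_{(a)}}\ \varinjlim_{U\subset\ol{\{x\}}}T^{a+b}(U)^\vee\ \Rightarrow\ T^{a+b}(X)^\vee .
\end{equation}
Let $\St(X)$ be its row $b=0$, so that $\St(X)_a=\bigoplus_{x\in X_{(a)}}\St(k(x))$.

There is a similar spectral sequence for $X\mapsto H^*_c(\ol X,\Lambda)^\vee$, and we recall why its row $b=0$ is the complex \eqref{eq:Gersten}. Geisser's duality theorem \cite{Gei} gives, for every $n$, natural isomorphisms
\[H^i_c(\ol X,\ZZ/n)^\vee\simeq\mathrm{CH}_0(\ol X,i;\ZZ/n)\]
compatible with localization sequences. At a point $x\in\ol X_{(a)}$, the colimit of the right side for $i=a$ is $K^M_a(\ol k(x))/n$, by the theorem of Nesterenko--Suslin and Totaro \cite{Tot}. Up to sign, the boundary maps are given by tame symbols and norms \cite[\S3]{GL}.

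The natural maps $T(X)\to E(X)\to R\Gamma_c(\ol X,\Lambda)$ induce a $G$-invariant map from \eqref{eq:Gersten} to $\St(X)$. So we obtain a map of complexes
\[\gamma_X:\KC(X)\to\St(X).\]
By \eqref{eq:good}, we have $(H^a_c(\ol U,\Lambda)^\vee)_G=E^a(U)^\vee$ for $U$ good of dimension $a$. Hence the component of $\gamma_X$ at $x\in X_{(a)}$ is the middle map of the exact sequence
\begin{equation}\label{eq:gamma}
\varinjlim_UC^a(U)^\vee\to\varinjlim_UE^a(U)^\vee\to\varinjlim_UT^a(U)^\vee\to\varinjlim_UC^{a-1}(U)^\vee ,
\end{equation}
where $U$ runs through the nonempty open subschemes of $\ol{\{x\}}$.

\begin{theo}\label{thm:cousin}
Let $X$ be a scheme over any field $k$.
\begin{itemize}
\item[(1)] For each $m\geq 0$, there is a closed $Z\subset X$ with $\dim Z\leq m$ such that $H^m_{c,\cdh}(X,\Lambda)\to H^m_{c,\cdh}(Z,\Lambda)$ is injective.
\item[(2)] We have $H_a(\St(X))\simeq H^a_{c,\cdh}(X,\Lambda)^\vee$ for all $a$, and $\gamma_X$ is surjective.
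\end{itemize}
\end{theo}
\begin{proof}
By Corollary \ref{cor:anyfield} and Lemma \ref{lem:detect}, the functor $C^m$ vanishes generically in dimension $>m$. The same holds for $E^m$ by \eqref{eq:good}. By \eqref{eq:les} and Remark \ref{rem:ext}, it then holds for $T^m$. This argument applies to all sheaves $M$, so (1) follows from Lemma \ref{lem:detect}.

It also follows that the terms of \eqref{eq:niveau} vanish for $b<0$. They vanish for $b>0$ by (B1). So the spectral sequence has a single row, which gives the isomorphism in (2). Finally, the last term of \eqref{eq:gamma} is zero, because $C^{a-1}$ vanishes generically in dimension $a$.
\end{proof}

\subsection{Milnor $K$-theory}

\begin{theo}\label{thm:main}
Let $X$ be a scheme over a Hilbertian field. Then $\gamma_X$ is an isomorphism of complexes. It induces isomorphisms of finite groups
\[H_a(\KC(X))\simeq H^a_{c,\cdh}(X,\Lambda)^\vee .\]
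If $X$ is smooth, proper and connected, these groups are $\Lambda$ for $a=0$ and zero for $a>0$.
\end{theo}
\begin{proof}
By Theorem \ref{thm:Hilbert} and Lemma \ref{lem:detect}, both $C^a$ and $C^{a-1}$ vanish generically in dimension $a$. So both outer terms of \eqref{eq:gamma} are zero, and $\gamma_X$ is bijective. The other assertions follow from Theorem \ref{thm:cousin}(2), Corollary \ref{cor:finite} and Proposition \ref{prop:cdh}(2).
\end{proof}

\begin{rema}
Some hypothesis on $k$ is needed. Let $k$ be algebraically closed with $n$ invertible, and let $X$ be a smooth proper connected curve of genus $g$. Then $H_1(\KC(X))\simeq\Lambda^{2g}$, while $H^1_{\cdh}(X,\Lambda)=0$. On the other hand, for every field $k$, Lemma \ref{lem:basechange} and Theorem \ref{thm:main} give
\[H^a_{c,\cdh}(X,\Lambda)^\vee\simeq H_a(\KC(X_{k(t)})).\]
\end{rema}

\subsection{Negative $K$-theory and a Hasse principle}

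\begin{coro}\label{cor:negK}
Let $X$ be proper of dimension $d$ over a Hilbertian field. Then
\[\Hom(K_{-d}(X),\ZZ/n)\simeq\Ker\bigl(\KC(X)_d\to\KC(X)_{d-1}\bigr).\]
\end{coro}
\begin{proof}
As $H^{d+1}_{\cdh}(X,\ZZ)=0$, the isomorphism \eqref{eq:KST} gives $K_{-d}(X)/n\simeq H^d_{\cdh}(X,\Lambda)$. Apply Theorem \ref{thm:main} with $a=d$.
\end{proof}

Let $F/k$ be finitely generated of transcendence degree $d$, and put $F_{\ol k}=(F\otimes_k\ol k)_{\mathrm{red}}$, a finite product of fields. A \emph{Parshin chain} on $F$ is a sequence $v=(v_1,\dots,v_d)$, where $v_1$ is a divisorial valuation of $F/k$ and $v_{i+1}$ is a divisorial valuation of the residue field of $v_i$. Summing the iterated tame symbols over the finitely many chains on $F_{\ol k}$ above $v$, we get a $G$-invariant map
\[\partial_v:K^M_d(F_{\ol k})/n\to\ZZ/n .\]

\begin{coro}\label{cor:Hasse}
If $k$ is Hilbertian, the map
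\[(\partial_v)_v:\bigl(K^M_d(F_{\ol k})/n\bigr)_G\to\prod_v\ZZ/n\]
is injective for every $n$.
\end{coro}
\begin{proof}
We use induction on $d$. For $d=0$, the group $G$ permutes the factors of $F_{\ol k}$ transitively, and the assertion is clear.

Let $d\geq1$, and let $\xi$ be in the kernel. Let $X$ be a normal projective model of $F$, and view $\xi$ as an element of $\KC(X)_d$. Let $x\in X_{(d-1)}$ correspond to the valuation $v_1$, and let $\xi_x$ be the component at $x$ of the boundary of $\xi$. Tame symbols are compatible with norms, so
\[\partial_{v'}\xi_x=\pm\partial_{(v_1,v')}\xi=0\]
for every Parshin chain $v'$ on $k(x)$. By induction $\xi_x=0$. Thus $\xi$ corresponds, by Corollary \ref{cor:negK}, to a homomorphism $\xi_X:K_{-d}(X)/n=T^d(X)\to\Lambda$.

Let $\rho:X'\to X$ be a morphism of such models. For a small enough common open subscheme $U$, the homomorphisms $\xi_X$ and $\xi_{X'}$ agree on $T^d(U)$. As $T^d(U)\to T^d(X)$ is surjective, we get $\xi_X=\xi_{X'}\circ\rho^*$. By a lemma of Kerz and Strunk \cite[Prop.~5]{KSt}, every element of $K_{-d}(X)$ is killed by some projective birational morphism $\rho$, whose source we may normalize. Hence $\xi_X=0$, and so $\xi=0$.
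\end{proof}

\end{document}
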